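\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fu}{\mathfrak{u}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{Exceptional collections on the quotient stacks $[V^{ss}/G]$}
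\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper Deligne--Mumford stack which is a GIT quotient
of a representation of a complex reductive group has a full exceptional
collection. The group may be disconnected and of any rank, and there is no
condition on the finite stabilizers or on the linearization. To construct
the collection we mutate the irreducible representations of the group along
a holomorphic family of critical values. A minimum principle shows that
these mutations have no monodromy, and this lets us separate the objects
supported on the unstable locus from the others.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex reductive group, not necessarily connected, let $V$ be
a representation of $G$, and let $\ell$ be a character. The stack
$X=[V^{ss}(\ell)/G]$ is called a \emph{linear GIT quotient}. The first full
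exceptional collections, found by Beilinson \cite{Bei} and Kapranov
\cite{Kap} on projective spaces and Grassmannians, live on quotients of
this kind. When $G$ is a torus, existence is Kawamata's theorem on
projective toric orbifolds \cite{Kaw}; see also \cite{BFK}. For nonabelian
groups, Craw \cite{Cra} treated quiver flag varieties, and Makarova and Meng
\cite{MM} treated a particular fine quiver moduli space. Halpern-Leistner
and Kemboi \cite{HK} asked which proper Deligne--Mumford linear GIT
quotients have full strong exceptional collections of vector bundles. They
constructed such collections for groups of rank two, with weights in an
open half-space and $\ell$ close to the anticanonical character, and for
certain towers of quotients. Recently Wuebben \cite{Wue} constructed
collections on smooth toric Fano varieties which are permuted by the
symmetries of the fan. By \cite{Ela} this covers some finite extensions of
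tori. To our knowledge, the existence of a full exceptional collection of
any kind has remained open in general. In this paper we prove it.

\begin{thm}\label{thm.main}
If $X=[V^{ss}(\ell)/G]$ is a proper Deligne--Mumford stack, then $D^b(X)$
has a full exceptional collection.
\end{thm}

For example, the theorem applies to the GIT quotient stack of a product of
projective spaces by a linear action of any reductive group, provided that
all semistable points are stable. It also applies to fine moduli spaces of
representations of acyclic quivers, and to the quotient stack of any smooth
projective toric variety by a group of symmetries of its fan.

There are two established ways to study $D^b(X)$. The first is to vary
$\ell$ until the quotient is empty \cite{Kaw,BFK}. This needs enough
characters to make the walls simple, whereas the character group of $G$ may
have rank one. The second is to embed $D^b(X)$ in $D^b([V/G])$ as a window
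\cite{HL}. The larger category is generated by an infinite exceptional
collection, but one must then find exceptional generators of the window.
Explicit generators are available for quasi-symmetric representations
\cite{HS,SV} and in rank two \cite{HK}. They cannot always be taken among
the irreducible representations, even for toric Fano varieties \cite{Efi}.

We also start from $D^b([V/G])$, but we do not describe the window. We
attach to each irreducible representation a critical value depending on a
complex parameter $t$, and we mutate as the values move. The main point is
that the result does not depend on the path followed by $t$. The first
place at which this could fail is a plurisuperharmonic function of any
additional parameters, so it is enough to check extreme values of those
parameters. For a torus this reduces the problem to the affine line. For a
general group we obtain an additional parameter from the cotangent bundle
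of the flag variety, and its extreme values reduce the problem to the
maximal torus. Finally, as $\Re t\to-\infty$ some of the values come to
rest. Their objects restrict to an exceptional collection on $X$, and the
other objects restrict to zero. The argument allows strictly semistable
points, and gives the following more general statement.

\begin{thm}\label{thm.artin}
Suppose that $\C[V]^G=\C$, and let $\ell$ be any character. Then every
object of $D^b([V^{ss}(\ell)/G])$ lies in a subcategory generated by a
finite exceptional collection.
\end{thm}

Several ingredients are familiar. The rule which turns moving critical
values into mutations comes from Picard--Lefschetz theory \cite{CV,Sei}.
Our critical point equation is the vacuum equation of the gauged linear
sigma model \cite{WitP,HV}, with an added quadratic term as in nonabelian
localization \cite{WitG}. The minimum principle is used as in the extension
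theorems of Hartogs and Bochner. No mirror theorem is assumed.

\subsection{Further directions}
Our objects are complexes, and we do not know when the collection can be
made strong, so the finer question of \cite{HK} remains open. The values
which come to rest satisfy equations of the type found in the quantum
cohomology of $X$. It would be interesting to compare our collections with
those predicted by Dubrovin's conjecture.

\begin{remark}[The ground field]
Complex analysis is used only to prescribe sequences of mutations. The same
proof works for a group and a representation over any algebraically closed
field of characteristic zero.
\end{remark}

\section{Background on mutations}

In this section we fix our conventions for mutations and prove the minimum
principle. The categories in which we mutate are $\C$-linear and
triangulated, with finite dimensional total morphism spaces $\Hom^\bullet$.
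A \emph{block} is a subcategory generated by a finite, possibly empty,
exceptional collection. Blocks are admissible, a mutation of a block is an
equivalent block, and mutations satisfy the braid relations \cite{BK}.

\subsection{Markings}
We call $\Re u$ the \emph{level} and $\Im u$ the \emph{height} of $u\in\C$.
Write $u\prec u'$ if $u$ is lower than $u'$, or has the same height and lies
to its left. A \emph{marking} of a finite set $S\subset\C$ in a category
$\cC$ is a family of blocks $(\cC_u)_{u\in S}$ such that
\[\Hom^\bullet(\cC_u,\cC_{u'})=0\qquad\text{for }u\prec u'.\]
When the points move without colliding, we \emph{transport} the marking as
follows. If two points exchange their order, the left one keeps its block,
and the block of the right one is mutated through it. By the braid
relations, transport depends only on the homotopy class of the motion. Let
$\cC_{<c}$ and $\cC_{\le c}$ be generated by the blocks of level $<c$ and
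$\le c$. We use three formal consequences of the definition.

\smallskip\noindent
(M1) A block is changed only by points on its left. Thus a marking of the
points to the left of a moving vertical line can be transported as long as
no point enters this half-plane. A \emph{quadrant} is the part of such a
half-plane above, or below, a horizontal line. If no point leaves a moving
left half-plane or quadrant, then the subcategory generated by its blocks
can only increase.

\smallskip\noindent
(M2) Suppose that $S$ is divided into clusters lying in disjoint discs. By
shrinking the discs, a marking of $S$ amounts to a \emph{coarse} marking of
their centers, together with a marking of each cluster which generates the
corresponding block. This description commutes with transport.

\smallskip\noindent
(M3) Vertical motions preserve the filtration $\cC_{\le c}$, and can be used
to separate the heights of different levels. Hence a marking amounts to
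this filtration together with a decomposition of each
$\cC_{\le c}/\cC_{<c}$ into blocks, ordered by height. The filtrations of
nearby configurations are generated by $\cC_{<c}$ and these components. In
particular, attach the members $E_i$ of an exceptional collection to moving
points $u_i$, where several objects may share a point. The filtrations
$\langle E_i:\Re u_i\le c\rangle$ define markings compatible with transport,
provided that
\begin{equation}\label{eq.tie}
\Hom^\bullet_{\cC_{\le c}/\cC_{<c}}(E_i,E_j)=0
\quad\text{whenever }\Re u_i=\Re u_j=c,\ \ \Im u_i<\Im u_j .
\end{equation}
We also recall that morphisms from $E_i$ to $E_j$ modulo a subcollection
depend only on those members which occur in a chain of nonzero morphism
spaces from $E_i$ to $E_j$. They vanish if there is no such chain.

\subsection{A minimum principle}\label{sec.min}
A \emph{family of values} over a complex manifold $P$ is a reduced analytic
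hypersurface $\cH\subset P\times\C$ whose part of level $\le c$ is proper
over $P$ for every $c$. A \emph{collision} is a point at which $\cH\to P$ is
not a local isomorphism. A \emph{marking below $A$ over $P$} consists of
markings of the values of level $<A$ in the fibers without collisions, which
are locally obtained from one another by transport. By (M2) it restricts to
any submanifold of $P$. ``Generic'' will mean outside a countable union of
local analytic hypersurfaces.

Fix $A>0$ and $0<\eta\le 1/2$, and let $\Sigma=\{-\eta<\Re z<A+1\}$.
Consider a family of values $w$ over $P\times\Sigma$ with the following
properties.
\begin{itemize}
\item[(a)] The branches of level at most $A+1$ satisfy
$|\partial w/\partial z-1|<1/2$, and all levels exceed $A$ where
$\Re z\ge A+1/2$.
\item[(b)] A marking below $A$ is given over $P\times\{|\Re z|<\eta\}$.
\item[(c)] For some $\omega>0$, the translation
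$(z,w)\mapsto(z+i\omega,w+i\omega)$ preserves the family and acts on the
given marking by an autoequivalence.
\end{itemize}
Fix a generic $p\in P$. By (a) and (M1) we can transport the marking to the
right along horizontal lines in $\{p\}\times\Sigma$, passing just above any
collision. Just before we reach a collision $(z_b,w_b)$ of level $\le A$,
the cluster which tends to $w_b$ has level $<A$, so it is marked. Call the
collision \emph{good} if the braid traced by the cluster around $z_b$
preserves its marking, and \emph{bad} otherwise. Let $m(p)$ be the minimum
of $A$ and the levels of the bad collisions.

\begin{lem}\label{lem.min}
The function $m$ extends to a plurisuperharmonic function on $P$. If $m=A$
identically, then the marking extends below $A$ over $P\times\Sigma$.
\end{lem}

\begin{proof}
Compare the markings obtained at $z$ along two paths which follow the same
horizontal line but pass the earlier collisions on different sides. Apply
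(M1) to a vertical line moving with speed $1/2$, and (M2) at each collision.
We find that the two markings agree below a level $c\le A$, unless an
earlier bad collision satisfies
\begin{equation}\label{eq.cause}
\Re w_b<c-\tfrac12\Re(z-z_b).
\end{equation}
If $m=A$ this never happens. Horizontal transport is then unambiguous and
locally compatible in $(p,z)$, which proves the second assertion.

Modulo (c), the collisions with $\Re z\ge0$ and level $\le A$ form a set
which is proper over $P$. Thus, for $p_0$ outside a closed pluripolar set,
they extend near $p_0$ to finitely many disjoint holomorphic sections
$(z_b(p),w_b(p))$, and two functions $z_b$ agree everywhere or nowhere. The
local braids are then independent of $p$.

We claim that a collision $b$ whose level at $p_0$ is at most $m(p_0)$
remains good, or remains bad, near $p_0$. Use induction on $\Re z_b(p_0)$.
The path used to reach $z_b(p)$ differs from the continuation of the path at
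$p_0$ only in the side on which it passes certain strictly earlier
collisions. By \eqref{eq.cause}, only those of level $<m(p_0)$ at $p_0$ can
affect the cluster of $b$. These are good at $p_0$, and hence near $p_0$.
This proves the claim.

It follows that near $p_0$ the function $m$ is the minimum of $A$ and
finitely many pluriharmonic functions $\Re w_b(p)$. It is also locally
bounded below on $P$. Closed pluripolar sets are removable for
plurisuperharmonic functions which are locally bounded below
\cite[Section 2.9]{Kli}.
\end{proof}

We apply the lemma on tubes, that is, on domains defined by conditions on
real parts. By the three lines theorem, if $m$ is bounded and
plurisuperharmonic on a convex tube, then its infimum over imaginary parts
is a concave function of the real part.

\section{Torus equivariant categories and critical values}\label{sec.torus}

Let $T$ be a torus with character lattice $M$, and let $V$ be a
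representation with weights $\beta_1,\dots,\beta_n$. Denote by $\O(\chi)$
the line bundle defined by $\chi\in M$. On $[V/T]$ there are morphisms from
$\O(\chi)$ to $\O(\chi')$ only if $\chi'-\chi$ is a sum of weights of $V$.
We assume that $M_\R$ has a rational inner product with
\[(\beta_j,\beta_k)>0\qquad\text{for all }j,k.\]
We extend it bilinearly to $M_\C$, and write $\|\cdot\|$ for the Hermitian
norm.

\subsection{The critical values}
A \emph{critical point} over $\theta\in M_\C$ is an element $\sigma\in M_\C$
for which the numbers $x_j=(\beta_j,\sigma)$ are nonzero and
\begin{equation}\label{eq.crit}
\sigma+\sum_j\beta_j\log x_j\in\theta+2\pi iM .
\end{equation}
Its \emph{value} is $u=-\frac12(\sigma,\sigma)-\sum_jx_j$. We always write
$a=\Re\theta$ and $\sigma=\lambda+i\mu$, so that
\begin{equation}\label{eq.real}
a=\lambda+\sum_j\beta_j\log|x_j|.
\end{equation}

\begin{eg}
For $\Gm$ acting by scalars on $\C^n$, the equation is
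$\sigma^ne^\sigma=e^\theta$. When $a\gg0$ the solutions are indexed by the
integers, as are the line bundles on $[\C^n/\Gm]$. When $a\to-\infty$,
exactly $n$ solutions tend to zero. They account for an exceptional
collection on $\mathbb P^{n-1}$.
\end{eg}

\begin{lem}\label{lem.est}
There is a constant $C$, depending only on $n$ and on positive upper and
lower bounds for the $(\beta_j,\beta_k)$, such that
\begin{enumerate}
\item $du=-(\sigma,d\theta)$;
\item $\|\sigma\|^2\le4\Re u+C(1+\|a\|^2)$;
\item $\Re x_j\ge(\beta_j,a)-C\log(2+\|\sigma\|)$;
\item $\sum_j\bigl|\log|x_j|\bigr|\le C\bigl(\|a\|+\log(2+\|\sigma\|)\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), differentiate \eqref{eq.crit} and pair with $\sigma$. Pairing
\eqref{eq.real} with $\lambda$ gives
\[\Re u=\tfrac12\|\sigma\|^2-(\lambda,a)+\sum_j\Re x_j\,(\log|x_j|-1),\]
which implies (2). Pairing it with $\beta_j$ gives
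$\Re x_j=(\beta_j,a)-\sum_k(\beta_j,\beta_k)\log|x_k|$, which implies (3).
The same identity, for an index with $|x_j|\le1$ if there is one, gives (4).
\end{proof}

By (2) and (4), the manifold of pairs $(\theta,\sigma)$ is proper over
$M_\C$ below each level. The values therefore form a family over $M_\C$.
From (1) and (2) we obtain the following bound.

\smallskip\noindent
(P) Consider a path of length at most $l\ge1$ on which $\|a\|\le l$. A value
of level at most $l^2$ at one point of the path has level $O(l^2)$ along the
whole path. By (M1), the marking below $l^2$ at one end is determined by the
marking below $O(l^2)$ at the other.

\smallskip
From now on $R$ is a large real number, and $c,C$ denote positive constants
independent of $R$. Call $\theta$ \emph{positive of size $R$} if
$\|a\|\le CR$ and $(\beta_j,a)\ge cR$ for all $j$. The map
$\sigma\mapsto\nu=\sigma+\sum\beta_j\Log x_j$ has derivative $1+O(1/R)$ on
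the convex set where all $\Re x_j\ge cR/4$. It has an inverse
$\sigma(\nu)=\nu+O(\log R)$ on the set
\[\Re(\beta_j,\nu)\ge cR/2\ \text{ for all }j,\qquad\|\nu\|\le R^{20}.\]
Let $U(\nu)$ be the value of $\sigma(\nu)$, so that $dU=-(\sigma,d\nu)$. By
Lemma \ref{lem.est}, the critical points of level $O(R^{10})$ over a positive
$\theta$ are labeled by weights $\chi$, and their values are
\[u_\chi=U(\theta+2\pi i\chi).\]
Adding a weight of $V$ to $\chi$ strictly lowers the height of $u_\chi$.
Hence the blocks $\langle\O(\chi):u_\chi=u\rangle$ form a marking below
$R^{10}$, compatible with transport. We call it the \emph{elementary
marking}. It is \emph{equivariant}, in the sense that
\begin{equation}\label{eq.equiv}
\cC_u(\theta+2\pi i\gamma)\otimes\O(\gamma)=\cC_u(\theta)
\qquad(\gamma\in M).
\end{equation}
The goal of this section is the following result.

\begin{prop}\label{prop.torus}
The elementary markings extend to an equivariant marking in $D^b([V/T])$ of
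all the values over $M_\C$.
\end{prop}

Values of level $R^{10}$ move with speed $O(R^5)$. The elementary marking of
size $R$ is therefore obtained by transport from that of size $2R$. Letting
$R\to\infty$ along a generic ray, we get a marking of all the values over
one point. We must show that its monodromy is trivial; equivariance is then
inherited. By (P), we can work with one loop and one bound on the level at a
time.

\subsection{A comparison lemma}
We consider two restriction functors $\cB\to\cA$, $E\mapsto\bar E$, each
with a finite set $\Gamma$ of weights.
\begin{itemize}
\item[(I)] Restriction from $[V/T]$ to $[\mathbb A^1/T]$, where $\mathbb A^1$
is the $j$-th coordinate axis. Here $\Gamma=\{\beta_k:k\ne j\}$.
\item[(II)] Restriction from $[(V\times\fu)/B]$ to $[V/T]$, where $B$ is a
Borel subgroup with maximal torus $T$ in a reductive group acting on $V$,
and $\fu$ is the nilradical of its Lie algebra. Here $\Gamma$ is the set of
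roots of $\fu$. We assume that these roots and the $\beta_j$ lie in an open
half-space.
\end{itemize}
All the categories are those generated by the $\O(\chi)$. In both cases
$\Hom^\bullet(E,F)\to\Hom^\bullet(\bar E,\bar F)$ is bijective if
\begin{equation}\label{eq.van}
\Hom^\bullet(\bar E(\gamma),\bar F)=0
\quad\text{for every nonempty sum $\gamma$ of elements of $\Gamma$.}
\end{equation}
Indeed, filter by the powers of the ideal of the subspace and, in case (II),
by the degree in the Chevalley--Eilenberg complex of $\fu$. The filtration
on $T$-invariants is finite, and its remaining graded pieces compute the
groups \eqref{eq.van}.

\begin{lem}\label{lem.compare}
Let $\Omega\subset M_\C$ be a convex tube on which $\|a\|\le CR$, containing
positive parameters of size $R$. Suppose that
\begin{enumerate}
\item $\Re(\gamma,\sigma)\ge1$ for all $\gamma\in\Gamma$ and all critical
points of level at most $R^5$ over $\Omega$;
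\item the elementary marking in $\cA$ extends to an equivariant marking
below $R^5$ over $\Omega$.
\end{enumerate}
Transport the elementary marking in $\cB$ along a path of length $O(R)$ in
$\Omega$, lying on a complex line. If $R$ is large, any collision of level
$O(R^2)$ reached in this way is good.
\end{lem}

\begin{proof}
By (1), the line bundles do define an elementary marking in $\cB$. Let
$u,u'$ be values of level $O(R^2)$ over $\theta$, whose heights differ by
less than $1$. We claim that \eqref{eq.van} holds for $\bar E\in\cA_u$ and
$\bar F\in\cA_{u'}$.

By (P), both objects are built from line bundles whose weights lie in a ball
of radius $O(R)$. So we may assume that $\|\gamma\|\le R^2$. Along
$\theta+2\pi ir\gamma$, $0\le r\le1$, the relevant levels are $O(R^4)$, and
all heights decrease with speed $2\pi\Re(\gamma,\sigma)\ge2\pi$. Apply (M1)
to a descending lower quadrant, and then \eqref{eq.equiv}. We find that
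$\cA_u(\theta)\otimes\O(\gamma)$ lies in the subcategory generated by the
blocks over $\theta$ of height at most $\Im u-3$. These are lower than $u'$,
so the claim follows for generic $\theta$. For other $\theta$ it follows
from (M2).

Thus, as long as the blocks in $\cB$ restrict to those in $\cA$, restriction
is fully faithful on any group of blocks of nearly equal heights. It
therefore commutes with the next mutation, and by induction with the whole
transport. The same applies to a small loop around a collision. That loop
acts trivially in $\cA$, and hence in $\cB$.
\end{proof}

\subsection{The affine line}

\begin{lem}\label{lem.line}
In case (I), suppose that $(\beta_k,a)\ge cR$ on $\Omega$ for all $k\ne j$.
Then conditions (1) and (2) of Lemma \ref{lem.compare} hold for large $R$.
\end{lem}

\begin{proof}
Condition (1) follows from Lemma \ref{lem.est}(3). Put $\beta=\beta_j$ and
$b=(\beta,\beta)$. The category $\cA$ is an orthogonal sum, over
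$M/\Z\beta$, of derived categories of graded $\C[x]$-modules. In one summand
write $[\O(\chi)]=e_\chi-e_\infty$. The indecomposable objects are line
bundles and cyclic torsion modules, up to shift. They are determined by
their classes, which are the roots $e_p-e_q$ of type $A$ for the symmetrized
Euler form. Thus an exceptional object, up to shift, is an unordered pair of
labels in $(\chi+\Z\beta)\cup\{\infty\}$. Mutation through it acts by the
transposition of these labels.

We now attach a pair of labels to each critical point of level at most
$R^7$. Let $U_j$ be the function $U$ formed with the weights $\beta_k$,
$k\ne j$. Equation \eqref{eq.crit} says that, for a unique coset
$\chi+\Z\beta$, a logarithm $y_0$ of $x_j$ is a critical point of
\[y\longmapsto U_j(\theta+2\pi i\chi-y\beta)-e^y,\]
with critical value $u$. Choose $\chi$ so that $|\Im y_0|\le\pi$. Then
$y_0=O(R)$ by Lemma \ref{lem.est}(4). After subtracting a constant, the
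function is $f(y)=F(y)-e^y$, where
\begin{equation}\label{eq.F}
F(0)=0,\qquad F'(0)=O(R^4),\qquad F''=-b+O(1/R)
\end{equation}
on the domain $\Re y\le\sqrt R$, $|y|\le R^{11}$. In particular
$f(y_0)=O(R^5)$.

Let $h$ be an odd multiple of $\pi$ nearest to $R^5$. On the boundary of the
region $|\Im y|<\max(h,-2\Re y)$ we have $\Re f\ge cR^{10}$, because
$-e^y>0$ on its horizontal part. So the two lifts from $y_0$ of the leftward
ray from $f(y_0)$ stay in this region. There, $|f|\le2R^{20}$ forces
$\Re y\le21\log R$ and $y=O(R^{10})$. Hence, unless they meet another
critical point, the lifts continue until $\Re f=-R^{20}$. By \eqref{eq.F},
each then lies on one of the simple sheets
\[y=20\log R+2\pi im+o(1)\quad(m\in\Z),\qquad
y=-\sqrt{2/b}\,R^{10}(1+o(1)).\]
Label these sheets by $\chi-m\beta$ and by $\infty$, respectively. When a
critical value from the same coset crosses our ray, the monodromy of $f$
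changes our two labels by the transposition of its own two labels. This is
exactly the rule for mutations.

At a positive parameter the labels are $\{\chi,\infty\}$. To see this,
deform $F$ linearly to $F_0=Ry-by^2/2$. Throughout the deformation
\eqref{eq.F} holds and $\Re F'\ge cR$. The critical points are the solutions
of $y=\Log F'(y)+2\pi im$. If $m$ is allowed to be real, the derivative of
$F(y)-F'(y)$ with respect to $m$ is $2\pi iF'(y)$. The critical values
therefore have distinct heights, and the labels do not change. For $F_0$ and
$m=0$ the two lifts make up the real axis, which gives the assertion.

Now transport the elementary marking along any generic path of length at
most $R^3$ in $\Omega$. By (P) and the above, below $R^6$ each critical point
carries the object defined by its labels. This object depends only on the
endpoint, and the construction is equivariant. This proves (2).
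\end{proof}

\subsection{Proof of Proposition \ref{prop.torus} for independent weights}
Suppose that the $\beta_j$ are linearly independent. Choose $v_j\in M_\Q$
with $(\beta_k,v_j)=-\delta_{jk}$. Let $P_0$ be the tube over the ball of
radius $cR$ about $-R\sum v_j$, with $c$ small. Put $A=n+1$, take
$\eta<1/(4n)$, and consider
\[\theta=\theta_0+R\sum_jz_jv_j,\qquad w=\frac{u}{KR^2}+\sum_jz_j
\qquad(\theta_0\in P_0,\ z_j\in\Sigma).\]
Translations and positive dilations do not affect markings. By Lemma
\ref{lem.est}, we have $\Re w\ge\sum\Re z_j-O(1/K)$, and the branches of
level at most $A+1$ satisfy $\partial w/\partial z_j=1+O(K^{-1/2})$. So for a
large constant $K$, condition (a) of Section \ref{sec.min} holds in each
variable $z_j$.

Where all $|\Re z_j|<\eta$ we have the elementary marking. We extend it in
the variables $z_1,\dots,z_n$ in turn. Condition (c) holds at each stage by
equivariance. At the $k$-th stage, $m$ is a bounded plurisuperharmonic
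function of $\theta_0$, of $z_1,\dots,z_{k-1}\in\Sigma$, and of
$z_{k+1},\dots,z_n$ with $|\Re z_j|<\eta$. If $|\Re z_j|<\eta$ for all
$j\ne k$, then $m=A$ by Lemmas \ref{lem.compare} and \ref{lem.line}. If some
$\Re z_j$ is close to $A+1$, then $m=A$ because all levels exceed $A$. This
covers all corners of the box $(-\eta,A+1)^{k-1}$. By concavity $m=A$
everywhere, and Lemma \ref{lem.min} extends the marking.

Setting all $z_j=1$, we get a marking of the values $u$ below $KR^2$ over
the tube $\|a\|<cR$. It is obtained by transport from the elementary
marking. Since $R$ is arbitrary, the monodromy is trivial. \qed

\subsection{Proof of Proposition \ref{prop.torus} in general}
We first note that three distinct branches $u_1,u_2,u_3$ are not collinear
on an open set of parameters. Otherwise they would satisfy a nontrivial real
relation $\sum c_iu_i=0$ with $\sum c_i=0$. Continue it to positive
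parameters, where
\[u_{\chi}=U(\theta)-2\pi i(\sigma(\theta),\chi)+2\pi^2(\chi,\chi)+O(1/R)\]
for fixed $\chi$. We get $\sum c_i\chi_i=0$ and
$\sum c_i(\chi_i,\chi_i)=0$, which contradicts strict convexity.

Fix a generic real analytic loop based at a positive parameter, and a bound
on the levels which is sufficient for (P). By (M3) we may measure height by
$\Im u+\varsigma\Re u$. Choose $\varsigma$ small and generic. Then along the
loop the relevant values cross in pairs, at finitely many times. Each
critical point $\sigma$ carries an exceptional object $E_\sigma$, and
objects with the same value are orthogonal.

Let $\tilde T=T\times\Gm^n$ act on $V$, the second factor scaling the
coordinates. Its weights are independent. Give $M\oplus\Z^n$ the orthogonal
sum of our inner product and $\delta$ times the standard one, with
$\delta>0$ small and rational. The estimates of Lemma \ref{lem.est} are
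uniform in $\delta$. A critical point over $(\theta,0)$ has the form
$(\tilde\sigma,-y)$, where
\[e^{y_j}=(\beta_j,\tilde\sigma)-\delta y_j,\qquad
\tilde\sigma+\sum_j\beta_jy_j\in\theta+2\pi iM .\]
At bounded level, $\tilde\sigma$, $\Re y$ and $\sqrt\delta\,y$ are bounded.
These equations are thus an $O(\sqrt\delta)$ perturbation of
\eqref{eq.crit}, whose solutions are simple along the loop. Their solutions
correspond to pairs $(\sigma,\kappa)$, where $\kappa\in\Z^n$ records the
choice of logarithms $y$. Their values are
\begin{equation}\label{eq.lift}
\tilde u=u+\tfrac{\delta}{2}|\Im y|^2+O(\sqrt\delta).
\end{equation}
All of this persists when we perturb the loop slightly to make it generic
for $\tilde T$. At the base point, $(\sigma,\kappa)$ carries the line bundle
$\O(\chi,\kappa)$, where $E_\sigma=\O(\chi)$.

We claim that, away from short intervals around the crossing times,
$(\sigma,\kappa)$ carries $\tilde E_\sigma(\kappa)$, where $\tilde E_\sigma$
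is a $\tilde T$-equivariant lift of $E_\sigma$ independent of $\delta$. Note
that
\begin{equation}\label{eq.sum}
\Hom^\bullet_T(E_\sigma,E_{\sigma'})=\bigoplus_{\kappa}
\Hom^\bullet_{\tilde T}(\tilde E_\sigma,\tilde E_{\sigma'}(\kappa)).
\end{equation}
In particular the lifts over one value are mutually orthogonal.

Consider an interval in which $u$ crosses $u'$, with $u$ on the left. By
\eqref{eq.sum}, a lift over $u'$ has only finitely many different mutations
through sets of lifts over $u$. Hence there is a $D$, independent of
$\delta$, such that all lifts and all these mutations are orthogonal when
their indices $\kappa$ are more than $D$ apart. When the indices are a
bounded distance apart, \eqref{eq.lift} shows that the relative position of
the two values is that of the values for $T$, up to $O(\sqrt\delta)$.

It follows, by induction on the crossings for $\tilde T$, that the lifts
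over $u$ stay fixed, and that each lift over $u'$ is mutated through those
which it has passed. Indeed, the only further case is a crossing of two
nearby lifts over $u'$. They have been mutated through the same objects, so
they are still orthogonal. At the end of the interval \eqref{eq.sum} shows
that we have a lift of the mutation of $E_{\sigma'}$. Between the intervals
all crossings are orthogonal. This proves the claim.

The monodromy for $\tilde T$ is trivial, so at the end of the loop the lifts
are again the elementary line bundles, up to shift. The same is then true of
the $E_\sigma$. \qed

\section{The derived category of the stack $[V/G]$}

We return to a reductive group $G$ with $\C[V]^G=\C$. Let $L=\O(\ell)$, so
that $V^{ss}$ is the locus where some invariant section of a positive power
of $L$ is nonzero.

We may assume that a central $\Gm\subset G$ acts on $V$ with weight one and
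that $\ell$ is positive on it. Indeed, the ring of invariant sections is
finitely generated, so for large $N$ a nonzero section $f$ of $L^k$, $k>0$,
has polynomial degree less than $Nk$. Replace $(G,V,\ell)$ by
$(G\times\Gm,V\oplus\C,(\ell,N))$, with $\Gm$ acting by scalars. The new
sections are spanned by the $fx^{Nk-\deg f}$ with $f$ homogeneous. So the
new semistable locus is $V^{ss}\times\Gm$, and the quotient stack is
unchanged.

Let $H\to G^\circ$ be the covering by the product of the connected center
and the simply connected cover of the derived group. Choose a maximal torus
and a Borel subgroup $T\subset B\subset H$. We call the roots of $B$
positive, and denote their half sum by $\rho$. Let $W$ be the finite group
of automorphisms of $M$ induced by the normalizer in $G$ of the image of
$T$. Let $\deg:M_\R\to\R$ be the pairing with the central $\Gm$. Choose a
rational $W$-invariant positive semidefinite form $[\ ,\ ]$ with kernel
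$\R\ell$, and put
\[(\chi,\chi')=\deg\chi\,\deg\chi'+\epsilon\,[\chi,\chi'],\]
where $\epsilon>0$ is small and rational. Then
$(\beta_j,\beta_k)=1+O(\epsilon)$. So Section \ref{sec.torus} applies, and
the constants in Lemma \ref{lem.est} do not depend on $\epsilon$.

\begin{thm}\label{thm.G}
For small $\epsilon$, the values over the line $\theta=t\ell$, $t\in\C$,
have a marking in $\cG=D^b([V/G])$ such that
\begin{equation}\label{eq.L}
\cG_u(t+2\pi i)\otimes L=\cG_u(t).
\end{equation}
Each object $E\in\cG$ lies in $\cG_{<C_E(1+|t|^2)}(t)$ for some constant
$C_E$.
\end{thm}

To prove this we work over the plane $\theta=t\ell+\zeta\rho$. For a Borel
subgroup $B'\supset T$, let $\cB_{B'}$ be the category generated by the line
bundles $\O(\chi)$ on $[(V\times\fu')/B']$. They form an exceptional
collection. There are morphisms from $\O(\chi)$ to $\O(\chi')$ only if
$\chi'-\chi$ is a sum of weights of $V$ and roots of $B'$. We will use
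$\cB_B$ for $\Re\zeta\ge0$, and the opposite Borel subgroup $B^-$ for
$\Re\zeta\le0$.

\subsection{Changing the Borel subgroup}
Let $p\in M_\R$ satisfy $\langle\alpha^\vee,p\rangle\notin\Z$ for all roots
$\alpha$. Call a finite set $S\subset M$ \emph{$p$-convex} if, together with
$\chi$, it contains every point of each root string $\chi+\Z\alpha$ which is
closer to $p$. Let $\langle S\rangle$ be generated by the $\O(\chi)$ with
$\chi\in S$. The next lemma is a form of the known relation between braid
functors and filtrations by weights on the Springer resolution
\cite{Bez,BR}.

\begin{lem}\label{lem.flop}
There is an equivalence $\cB_B\to\cB_{B^-}$ which takes $\langle S\rangle$
to $\langle S\rangle$ for every $p$-convex $S$. Moreover, let
$\chi\ne\chi'$ be weights of the same degree outside $S$. If $S$,
$S\cup\{\chi\}$ and $S\cup\{\chi'\}$ are $p$-convex, then $\O(\chi)$ and
$\O(\chi')$ are orthogonal modulo $\langle S\rangle$.
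\end{lem}

\begin{proof}
For the first assertion it suffices to treat two Borel subgroups $B_1,B_2$
separated by one root $\alpha$. They generate a parabolic subgroup $Q$. Each
$Y_i=Q\times^{B_i}\fu_i$ is the product of a vector space and the minimal
resolution of an $A_1$ singularity, and both resolve the same affine
$Q$-variety. Over its smooth locus the two line bundles $\O(\chi)$ are
equivariantly isomorphic, because $\O(\alpha)$ is trivialized there by the
$\alpha$-coordinate.

Choose $\varpi\in M$ with $\langle\alpha^\vee,\varpi\rangle=1$, and $k\in\Z$
with $k<\langle\alpha^\vee,p\rangle<k+1$. On each $Y_i$ the bundle
$\O(k\varpi)\oplus\O((k+1)\varpi)$ is tilting, with reflexive endomorphism
algebra \cite{VdB}. The two algebras are therefore equivariantly isomorphic.
After taking the product with $V$ and the quotient by $Q$, we get an
equivalence which matches the bundles $I\otimes\O(j\varpi)$, for
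$j\in\{k,k+1\}$ and all representations $I$ of $Q$. A nonempty intersection
of $S$ with an $\alpha$-string is an interval on which $\alpha^\vee$ has mean
$k$ or $k+1$. It is thus the set of weights of such a bundle, with $I$
irreducible. Induction on the length of the interval shows that
$\langle S\rangle$ is preserved.

For the second assertion, the equivalence preserves each of the two line
bundles modulo $\langle S\rangle$, up to shift. A nonzero morphism would
make $\chi'-\chi$ both a sum of positive roots and a sum of negative roots.
\end{proof}

\subsection{The marking for large $\Re t$}
Take $A=3$ and $\eta=1/2$ in Section \ref{sec.min}, and put
\begin{equation}\label{eq.plane}
t=R(1-z),\qquad w=\frac{u}{K'R^2}+z\qquad
(z\in\Sigma,\ \ |\Re\zeta|<2KR).
\end{equation}
We require $\epsilon K^2\le1$, so that $\|a\|\le CR$ with $C$ independent of
$K$ and $\epsilon$. As before, condition (a) holds for a large constant
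$K'$, which we fix. The constant $K$ is chosen in Section \ref{sec.sides}.
After that we take $\epsilon$ small, and finally $R$ large. The constants in
this subsection do not depend on $K$ or $\epsilon$.

For $|\Re z|<1/2$ the parameter $\theta$ is positive of size $R$. Put
$p=-(\Im\zeta)\rho/2\pi$. Call $\zeta$ \emph{singular} if $\Re\zeta=0$ and
$\langle\alpha^\vee,p\rangle\in\Z$ for some root $\alpha$. The singular
points form a discrete periodic set.

\begin{lem}\label{lem.start}
For $|\Re z|<1/2$, the filtrations $\langle\O(\chi):\Re u_\chi\le c\rangle$
define a marking in $\cB_B$, below $\Re w=A$, near every nonsingular $\zeta$
with $\Re\zeta\ge0$. The same holds in $\cB_{B^-}$ for $\Re\zeta\le0$. Near
a nonsingular point of the imaginary axis the two markings are identified by
an equivalence.
\end{lem}

\begin{proof}
Put $\delta=\sqrt\epsilon$. The relevant arguments of $U$ lie in the convex
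$W$-invariant set $\|\nu\|\le CR$, $\Re\deg\nu\ge R/2$. The Hessian of $U$
is $-(1+\sum\beta_j\otimes\beta_j/x_j)^{-1}$, and
$(\beta_j,\alpha)=O(\epsilon)$ for each root $\alpha$. Thus, if $\nu_0$ is
orthogonal to the roots and $\xi$ lies in their complex span,
\[U(\nu_0+\xi)=U(\nu_0)+\epsilon g,\qquad g=-\tfrac12[\xi,\xi]+e(\xi).\]
Here $e$ is invariant under reflections, so $e'(0)=0$. In the norm of
$[\ ,\ ]$ we have
\begin{equation}\label{eq.e}
\xi=O(R/\delta),\qquad e''=O(\epsilon/R),\qquad e'=O(\delta).
\end{equation}
In particular
$\Re(\alpha,\sigma)=\epsilon\bigl([\alpha,\rho]\Re\zeta+O(\delta)\bigr)$.

We check \eqref{eq.tie} for two weights $\chi\ne\chi'$ of the same level. We
may assume that $\chi'-\chi=\gamma_1+\gamma_2$, where $\gamma_1$ is a sum of
weights of $V$ and $\gamma_2$ is a sum of positive roots. We must show that
$u_{\chi'}$ is lower than $u_\chi$, or else that the morphisms vanish in the
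quotient. Suppose that $\gamma_1\ne0$ and $\Re\zeta\ge-\delta$. Between the
two critical points we have $\Re(\gamma_1,\sigma)\ge R/4$, while
$\Re(\gamma_2,\sigma)\ge-C\epsilon R$ by \eqref{eq.e}. So $u_{\chi'}$ is
lower. The same conclusion holds if $\gamma_1=0$ and
$\Re\zeta\ge C_1\delta$, for a large constant $C_1$.

We are left with $\gamma_1=0$ and $|\Re\zeta|\le C_1\delta$. The morphisms in
question depend only on one coset of the root lattice, so we work in that
coset and regard $g$ as a function of the weight. Since $e$ is even in the
direction of each root, for any weight $\psi$ we have
\begin{equation}\label{eq.string}
g(\psi+k\alpha)-g(\psi)=
k\Bigl(4\pi^2[\alpha,\psi+\tfrac k2\alpha-p]-2\pi i[\alpha,\rho]\Re\zeta\Bigr)
\bigl(1+O(\epsilon/R)\bigr).
\end{equation}
Here we use that an even function satisfies
$\phi(x+y)-\phi(x-y)=\frac12\int_{-x}^x\int_{-y}^y\phi''(r+s)\,dr\,ds$.

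\emph{Case 1.} Suppose that the distance from $i\Im\zeta$ to the singular
points exceeds $C_2(\epsilon/R)|\Re\zeta|$, with $C_2$ large. By
\eqref{eq.string}, $\Re g$ orders every root string by distance from $p$.
So the set $S$ of weights of smaller level is $p$-convex, as are
$S\cup\{\chi\}$ and $S\cup\{\chi'\}$. Lemma \ref{lem.flop} gives the
vanishing. This case includes a neighborhood of each nonsingular point of
the imaginary axis, so Lemma \ref{lem.flop} also gives the last assertion.

\emph{Case 2.} Otherwise $\zeta=\zeta_0+\omega$ with $\zeta_0$ singular,
$0<\Re\omega\le C_1\delta$ and $|\Im\omega|\le C_2(\epsilon/R)\Re\omega$.
Let $p_0$ and $g_0$ correspond to $\zeta_0$. The function $g_0$ is invariant
under the finite group $W_0$ generated by the reflections in the affine root
hyperplanes through $p_0$. By \eqref{eq.e},
\[g(\psi)=g_0(\psi)-2\pi i\,[\rho,\psi-p_0]\Re\omega+O(\delta\Re\omega).\]
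If $\chi$ and $\chi'$ lie in one $W_0$-orbit, this shows that $u_{\chi'}$ is
lower.

Suppose that they lie in different orbits. Let $S_0$ be the union of the
orbits on which $\Re g<\Re g(\chi)$ throughout. Let $O_1,\dots,O_r$ be the
other orbits which meet $\{\Re g\le\Re g(\chi)\}$. The function $\Re g$
varies by $O(\delta^2)$ on an orbit. On the other hand, by
\eqref{eq.string}, a move along a root string strictly toward $p_0$ lowers
$\Re g_0$ by at least a fixed positive constant. Such a move therefore takes
any point of $S_0$ or of an $O_i$ into $S_0$. Two points of a string which
are equidistant from $p_0$ lie in one orbit. Choose a generic $p_1$ close to
$p_0$, and order each $O_i$ by distance from $p_1$. Then the union of $S_0$
with arbitrary initial segments of the $O_i$ is $p_1$-convex.

It follows that the categories $\langle O_i\rangle$ are mutually orthogonal
modulo $\langle S_0\rangle$. Indeed, use induction on the sum of the lengths
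of two initial segments. Replace the last object of the first segment by its
projection to the left orthogonal of its predecessors. By induction it is
also orthogonal to the predecessors in the second segment. Its morphisms to
the last object of the second segment can thus be computed modulo all
predecessors, where they vanish by Lemma \ref{lem.flop}. The other direction
is symmetric. Orthogonality persists when we divide further by subcategories
of the individual $\langle O_i\rangle$. This proves \eqref{eq.tie}.
\end{proof}

\subsection{Extension of the marking}\label{sec.sides}
By Lemma \ref{lem.start} we can apply Lemma \ref{lem.min} to
\eqref{eq.plane}, locally in $\zeta$. Condition (c) is given by tensoring
with $\O(\ell)$. Whether a collision is good does not change under an
equivalence of categories. We therefore obtain a single bounded
superharmonic function $m(\zeta)$ on the strip $|\Re\zeta|<2KR$, the singular
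points being removable.

Suppose that $\Re\zeta>KR$. Let $\Omega$ be the tube over a small convex
neighborhood of the real parts of the parameters \eqref{eq.plane} with this
$\zeta$. For a positive root $\alpha$ and a critical point of level at most
$R^5$, equation \eqref{eq.real} and Lemma \ref{lem.est}(4) give
\[\Re(\alpha,\sigma)=\epsilon\Bigl([\alpha,a]-\sum_j[\alpha,\beta_j]
\log|x_j|\Bigr)\ge\epsilon R\,\bigl(K[\alpha,\rho]-C\bigr),\]
with $C$ independent of $K$ and $\epsilon$. Choose $K$ so that the last
factor is positive for all positive $\alpha$. For large $R$, condition (1) of
Lemma \ref{lem.compare} then holds in case (II), and the marking of Lemma
\ref{lem.start} is the elementary one. Condition (2) is Proposition
\ref{prop.torus}. Hence $m(\zeta)=A$.

The same argument with $B^-$ applies when $\Re\zeta<-KR$. By concavity,
$m=A$ on the whole strip. In particular, for generic $\zeta$ close to $0$
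with $\Re\zeta>0$, the marking in $\cB=\cB_B$ extends below $A$ over
$\Sigma$. Letting $\zeta\to0$ and using (M2), we obtain such a marking for
$\zeta=0$ as well. For $|\Re z|<1/2$ its filtration and graded blocks are
still generated by the line bundles.

\subsection{Proof of Theorem \ref{thm.G}}
Now $\zeta=0$. The category $\cG$ is generated by the exceptional bundles
$I\otimes\O$, with $I$ an irreducible representation of $G$. Let $\chi$ be
the highest weight of an $H$-constituent of $I$. For $\Re t\gg0$ attach
$I\otimes\O$ to the value $u_{\chi+\rho}$. This does not depend on the
constituent, because $U$ is $W$-invariant. A nonzero morphism between two
different bundles changes a highest weight by a nonempty sum of weights of
$V$, so it lowers the height. We obtain elementary markings in $\cG$, in
which some blocks may be zero. As in Section \ref{sec.torus}, they determine
a marking of all the values over one point. It suffices to prove that its
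monodromy is trivial. Then \eqref{eq.L} is inherited from the elementary
markings, and the last assertion follows from (P) and (M1).

Consider the zero section $\iota:[V/B]\to[(V\times\fu)/B]$ and the projection
$q:[V/B]\to[V/G]$. Define
\[\Psi(E)=\iota_*q^*E\otimes\O(\rho),\qquad
\Phi(F)=q_*\bigl(\iota^*F\otimes\O(\rho)\bigr).\]
Both $\det\fu$ and the relative canonical bundle of $q$ are $\O(2\rho)$.
Hence $\Phi$ is, up to shifts, both left and right adjoint to $\Psi$. The
functor $\Psi$ kills no nonzero object.

By the Koszul resolution, $\Psi(I\otimes\O)$ is built from line bundles whose
weights lie in the convex hull of $W(\chi+\rho)$. The function
$\psi\mapsto\Re u_\psi$ is $W$-invariant and strictly convex. So each of these
weights has value $u_{\chi+\rho}$ or has smaller level. By the
Borel--Weil--Bott theorem, $\Phi(\O(\psi))$ is zero or a shifted sum of
bundles attached to $u_\psi$. Thus both functors respect the filtrations and
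graded blocks of (M3). Being adjoint on both sides, they also respect left
and right orthogonals. It follows that
\[\Psi(\cG_u)\subset\cB_u,\qquad\Phi(\cB_u)\subset\cG_u,\]
and that these inclusions are preserved by transport.

Since $\Psi$ kills no nonzero object, $\cG_u$ consists exactly of the objects
of the marked subcategory which $\Psi$ sends into $\cB_u$. So a collision
which is good for $\cB$ is good for $\cG$. By Section \ref{sec.sides}, the
marking in $\cG$ has no monodromy below $K'R^2$ on $|\Re t|\le R$. Now let
$R\to\infty$. \qed

\section{Proof of Theorems \ref{thm.main} and \ref{thm.artin}.
The derived category of the stack $[V^{ss}/G]$}

In this section we restrict the marking of Theorem \ref{thm.G} to $X$, which
we assume to be nonempty.

\begin{lem}\label{lem.serre}
For $E,F\in\cG$ and $k\gg0$, restriction gives an isomorphism
\[\Hom^\bullet_{\cG}(E,F\otimes L^k)\cong\Hom^\bullet_X(E,F\otimes L^k).\]
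If $\Hom^\bullet_{\cG}(E,E\otimes L^k)=0$ for all $k\gg0$, then $E|_X=0$.
\end{lem}

\begin{proof}
Let $\pi$ be the map from $X$ to its projective good quotient. The functor
$\pi_*$ is exact, and a power of $L$ descends to an ample line bundle. The
first assertion reduces to the bundles $I\otimes\O$. For these it is Serre's
theorem, applied to the finitely generated modules of covariants. In the
second assertion, all high twists of the bounded coherent complex
$\pi_*R\mathcal{H}om(E,E)$ are acyclic. This complex is therefore zero, and
so is the identity of $E|_X$.
\end{proof}

\subsection{Fast and slow values}
Put $\tau=-\Re t$ and $s=(\sigma,\ell)$, so that $du=-s\,dt$.

\begin{lem}\label{lem.speed}
There is a $c>0$ with the following property. For any $K$ and all
sufficiently large $\tau$, a critical point of level at most $K\tau^2$ is
either \emph{fast}, meaning that $\Re s\le-c\tau$, or \emph{slow}, meaning
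that $|s|\le e^{-c\tau}$. Moreover
\[s=O(\tau),\qquad\Im s=\Im u/\tau+O(\log\tau).\]
\end{lem}

\begin{proof}
We have $\|\sigma\|=O(\tau)$ by Lemma \ref{lem.est}. Pairing \eqref{eq.real}
with $\sigma$ gives
\[-\tau s=\|\lambda\|^2-i\Im u+O(\tau\log\tau).\]
This proves the last formula, and shows that the point is fast if
$\|\lambda\|\ge c_1\tau$, where $c_1>0$ is a constant to be chosen.
Otherwise let $J$ be the set of indices with $|x_j|\le e^{-c_1\tau}$. By
\eqref{eq.real}, the distance from $\ell$ to the span of the $\beta_j$,
$j\in J$, is $O(c_1)$. There are finitely many such spans, so for small $c_1$
this one contains $\ell$. Then $s$ is a fixed linear combination of the
$x_j$, $j\in J$, and the point is slow.
\end{proof}

Fix $E_0\in\cG$. For $\tau\ge1$ and $|\Im t|\le1$ it lies in
$\cG_{<K\tau^2}(t)$, for some $K$. Once $\tau$ is large, the values in this
range move to the right with speed at most $e^{-c\tau}$ as $\tau$ increases.
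By (M1) there is a constant $A$ such that
\begin{equation}\label{eq.gen}
E_0\in\cG_{<A}(t)\qquad\text{for }\tau\gg0,\ |\Im t|\le1 .
\end{equation}
A slow branch of bounded level stays slow, and converges as $\tau\to\infty$.
Since the family is periodic in $\Im t$, there are finitely many limits below
any level. Increase $A$ so that it is not the level of a limit, and let $Z$
be the set of limits of level $<A$. From now on we consider only values of
level $<A$, with $\tau$ large. The slow values then form clusters within
$O(e^{-c\tau})$ of the points of $Z$.

We want the fast values to avoid these clusters. Let $Y$ be the set of $t$ at
which a fast value lies in $Z$. By (P), all values of bounded level continue
to values $u_\chi$ with $\|\chi\|=O(\tau)$, up to periodicity. So their
number is bounded by a polynomial in $\tau$. On the fast branches
$1\le|du/dt|\le C\tau$. Comparing the areas of their projections to the
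$t$-plane and the $u$-plane, we see that the number of points of $Y$ in a
unit square is also polynomially bounded. Furthermore, a fast value is within
$e^{-c\tau/2}$ of $Z$ only if $t$ is within $e^{-c\tau/2}$ of $Y$.

Call a generic $t$ \emph{admissible} if its distance from $Y$ exceeds
$e^{-c\tau/2}$, and \emph{clear} if this distance exceeds $e^{-c\tau/4}$. At
admissible points we pass to the coarse marking (M2), with one block $\cG_v$
for each $v\in Z$ and one for each fast value. Fix a small $\kappa_0>0$, and
consider the rays
\[t_\pm(r)=t_0+r(-1\pm i\kappa),\qquad r\ge0,\quad
\kappa_0/2\le\kappa\le\kappa_0 .\]
From a clear point $t_0$, the discs which are not admissible subtend an
exponentially small total angle. So for some $\kappa$ both rays are
admissible. The discs which are not clear also have exponentially small
radii. So there are $t_0$ and $\kappa$, with $|\Im t_0|\le1$ and
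$-\Re t_0$ arbitrarily large, for which both rays are clear.

Along the rays $du/dr=s(1\mp i\kappa)$. By Lemma \ref{lem.speed} and the
choice of $\kappa_0$, a fast value satisfies
\begin{equation}\label{eq.flow}
\frac{d\Re u}{dr}<0,\qquad
\pm\Bigl(\frac{d\Im u}{dr}-\frac{\Im u}{\tau}\Bigr)\ge c'\tau
\end{equation}
for a constant $c'>0$. Note also that $t_+(r)=t_-(r)+2\pi ik$ when
$r=\pi k/\kappa$.

\begin{lem}\label{lem.fast}
At a clear point $t_0$, the block of every fast value restricts to zero on
$X$.
\end{lem}

\begin{proof}
Let $E$ lie in the block of a fast value of height $h_0$, and choose
admissible rays from $t_0$. If $|h_0|\le|\Im v|$ for some $v\in Z$, put
$h(r)=h_0$. Otherwise put $h(r)=h_0\tau/\tau_0$, where $\tau_0=-\Re t_0$. The
horizontal line of height $h(r)$ never crosses a point of $Z$. By
\eqref{eq.flow}, fast values cross it only upward along $t_+$ and only
downward along $t_-$. They cross the level $A$ only to the left.

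By (M1), for $r>0$ the object $E$ is generated by the blocks above this line
at $t_+(r)$, and also by the blocks below it at $t_-(r)$. Take
$r=\pi k/\kappa$ and use \eqref{eq.L}. At $t_-(r)$, the object $E$ lies below
the line and $E\otimes L^k$ lies above it. So
$\Hom^\bullet(E,E\otimes L^k)=0$ for all $k>0$, and Lemma \ref{lem.serre}
applies.
\end{proof}

\subsection{The exceptional collection}

\begin{proof}[Proof of Theorem \ref{thm.artin}]
Every object of $D^b(X)$ is the restriction of some $E_0\in\cG$. Choose $A$
and $Z$ as above, and $t_0$ such that \eqref{eq.gen} holds and both rays are
clear. For $v\in Z$ let $E_v$ be the sum of an exceptional collection which
generates $\cG_v(t_0)$. Choose $k$ so large that Lemma \ref{lem.serre}
applies to all pairs $E_v,E_{v'}$. Put $r=\pi k/\kappa$ and $t_1=t_-(r)$.

Let $E_v^\pm$ be the image of $E_v$ under the mutations along $t_\pm$ up to
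time $r$. By \eqref{eq.L}, each of $E_v^-$ and $E_v^+\otimes L^k$ generates
$\cG_v(t_1)$ as a thick subcategory. The points of $Z$ do not move, so all
these mutations are through blocks of fast values. By Lemma \ref{lem.fast},
the morphisms which connect $E_v$ with $E_v^\pm$ become isomorphisms on $X$.

Along $t_-$, fast values pass $v$ only downward. By (M1), the cones which
relate $E_v$ to $E_v^-$ are generated by the blocks $\cG_u(t_1)$ with
$u\prec v$. Likewise, the cones which relate $E_v\otimes L^k$ to
$E_v^+\otimes L^k$ are generated by those with $u\succ v$. Hence for
$v\preceq v'$ in $Z$ we have isomorphisms
\begin{align*}
\Hom^\bullet_{\cG}(E_v^-,E_{v'}^+\otimes L^k)
&\cong\Hom^\bullet_{\cG}(E_v,E_{v'}\otimes L^k)\\
&\cong\Hom^\bullet_X(E_v,E_{v'}\otimes L^k)
\cong\Hom^\bullet_X(E_v^-,E_{v'}^+\otimes L^k),
\end{align*}
whose composite is the restriction map.

For $v=v'$ this shows that restriction to $X$ is fully faithful on the block
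$\cG_v(t_1)$. For $v\prec v'$ the first group is zero, so the images of these
blocks are semiorthogonal. Together they are therefore generated by a finite
exceptional collection in $D^b(X)$. This subcategory is thick and contains
each $E_v|_X$. By \eqref{eq.gen} and Lemma \ref{lem.fast}, it contains
$E_0|_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
If $X$ is proper and nonempty, then $\C[V]^G\subset H^0(X,\O)=\C$, so Theorem
\ref{thm.artin} applies. The quasi-coherent derived category of a
quasi-compact algebraic stack with quasi-finite separated diagonal is
compactly generated by a single perfect complex \cite[Theorem A]{HR}. Since
$X$ is smooth and of characteristic zero, this complex generates $D^b(X)$ as
a thick subcategory. By Theorem \ref{thm.artin} it lies in a subcategory
generated by a finite exceptional collection. Such a subcategory is thick, so
the collection is full.
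\end{proof}

\end{document}
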